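\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\disc{disc}
\DeclareMathOperator\Frob{Frob}
\DeclareMathOperator\NS{NS}

\def\bQ{{\mathbf{Q}}} \def\bZ{{\mathbf{Z}}} \def\bF{{\mathbf{F}}}
\def\bR{{\mathbf{R}}} \def\bC{{\mathbf{C}}} \def\bP{{\mathbf{P}}}
\def\cO{{\mathcal{O}}} \def\cA{{\mathcal{A}}} \def\cW{{\mathcal{W}}}
\def\rH{{\rm H}} \def\rR{{\rm R}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{question*}{Question}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{The number of points on a K3 surface over a finite field}
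\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every prime power $q$, the largest number of rational points on a K3 surface over $\bF_q$. The answer resembles Serre's for curves of genus two, and like his it involves the golden ratio.

For large $q$ we also determine which integers are the number of points on an ordinary K3 surface over $\bF_q$, apart from $O(\sqrt q)$ values next to the lower Weil bound. Near the upper bound there are gaps, which stop at a distance asymptotic to $2\sqrt3\,q^{3/4}$. The results are unconditional and hold in all characteristics.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Statement of the main results}
Let $q$ be a power of a prime $p$. By the Weil conjectures \cite{Deligne72} and the existence of an ample class, a K3 surface $X$ over $\bF_q$ satisfies
\[
	q^2-20q+1 \;\leq\; |X(\bF_q)| \;\leq\; q^2+22q+1.
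\]
We ask how large $|X(\bF_q)|$ can actually be, and which values it takes. For elliptic curves both questions were answered by Deuring and Waterhouse \cite{Waterhouse69}. The maximum for curves of genus two was found by Serre \cite{Serre20}, and the possible values for del Pezzo surfaces by Banwait, Fit\'e and Loughran \cite{BFL19}.

Put $m:=\lfloor 2\sqrt q\rfloor$. We call $q$ \emph{special} if $q>2$ is not a square and $p$ divides $m$. The two smallest special values are $3$ and $128$. Our main result settles the first question.

\begin{bigthm}\label{bigthm:maximum}
The largest number of rational points on a K3 surface over $\bF_q$ is
\[
	q^2+18q+1+\mu(q),
\]
where $\mu(3)=6$, and for $q\neq 3$
\[
	\mu(q)=\begin{cases}
	m^2 & \text{if $q$ is not special,}\\
	m^2-m-1 & \text{if $q$ is special and $2\sqrt q-m\geq \frac{\sqrt5-1}{2}$,}\\
	(m-1)^2 & \text{if $q$ is special and $2\sqrt q-m< \frac{\sqrt5-1}{2}$.}
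	\end{cases}
\]
\end{bigthm}

For example:
\[
\begin{array}{c|cccccccc}
q & 2&3&4&5&7&8&9&128\\ \hline
\max |X(\bF_q)| & 45&70&105&132&201&234&280&19150
\end{array}
\]
For square $q$ the theorem says that the Weil bound is attained, which is known (see Sch\"utt \cite{Schuett12}). The new case is that of odd powers of $p$.

For the second question we restrict to ordinary K3 surfaces, that is, to those with $|X(\bF_q)|\not\equiv 1 \bmod p$. Away from the ends of the interval there is no obstruction.

\begin{bigthm}\label{bigthm:interval}
There is an absolute constant $C$ such that the following holds for every $\eta>0$ and all $q\geq q_0(\eta)$. Every integer $N\not\equiv 1\bmod p$ with
\[
	q^2-20q+C\sqrt q \;\leq\; N \;\leq\; q^2+22q-(2\sqrt3+\eta)\,q^{3/4}
\]
is the number of rational points on a K3 surface over $\bF_q$.
\end{bigthm}

The remaining values at the upper end are best described in terms of the \emph{defect}
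\[
	\delta(X):=q^2+22q+1-|X(\bF_q)|.
\]
By a \emph{gap} we mean an integer $\delta$ prime to $p$, with $0<\delta\leq 3q$, that is not the defect of a K3 surface over $\bF_q$.

\begin{bigthm}\label{bigthm:gaps}
\leavevmode
\begin{enumerate}
\item Let $\delta$ be prime to $p$, with $0<\delta<\min(q,4q^{3/4})$. Then $\delta$ is the defect of a K3 surface over $\bF_q$ if and only if there are integers $e_2,e_3$ such that all roots of
$qy^3-\delta y^2+e_2y-e_3$
are real and non-negative, and $64q-16\delta+4e_2-e_3$ is a square.
\item As $q\to\infty$, the largest gap is $(2\sqrt3+o(1))\,q^{3/4}$, and the number of gaps is
\[
	\Big(\frac{4}{\sqrt3}+o(1)\Big)\Big(1-\frac1p\Big)\,q^{3/4}.
\]
\end{enumerate}
\end{bigthm}

In particular, the exponent $3/4$ and the constant $2\sqrt 3$ in Theorem~\ref{bigthm:interval} are optimal.

Kedlaya and Sutherland \cite{KS16} enumerated the candidate zeta functions of K3 surfaces over $\bF_2$. Taelman \cite{Taelman16} (conditionally) and Ito \cite{Ito19} (in large characteristic) constructed K3 surfaces with a given transcendental $L$-function, but only after an extension of the ground field, which changes the number of points. Closest to our results is the theorem of Auel--Engel--Kedlaya--Shaikh \cite{AEKS} and Brandhorst--Takada \cite{BT} that K3 surfaces without points over $\bF_q$ exist exactly for $q\leq 11$. We know of no earlier formula for the maximum for general~$q$.

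\subsection*{About the proofs}
The source of the gaps is an observation of Elsenhans and Jahnel \cite{EJ15}: a certain value of the characteristic polynomial of Frobenius is a square. If the defect is small, then at most six eigenvalues of Frobenius differ from $q$, and this condition becomes very restrictive. In \S~\ref{sec:eigenvalues} we deduce from it the upper bound in Theorem~\ref{bigthm:maximum}.

To produce surfaces we use Taelman's construction \cite{Taelman20} of ordinary K3 surfaces from lattices with a Frobenius endomorphism. This requires two things. The first is that a certain K3 surface over a $p$-adic field has potentially good reduction. For the surfaces that we need this is known if $p\geq5$ \cite{Matsumoto15,Ito19}. In \S~\ref{sec:reduction} we give a proof for all $p$, using an elliptic fibration with a fiber of type $\mathrm{II}^*$.

The second is a supply of lattices. We borrow these from knot theory, where an integral matrix $S$ gives a symmetric form $S+S^t$ with an isometry $\gamma=-S^{-1}S^t$ \cite{Seifert35,Levine69}. If $\det S=q$, then $q\gamma$ has the integrality properties of a Frobenius endomorphism, and the square of Elsenhans and Jahnel is the square of the Pfaffian of $S-S^t$. Explicit tridiagonal matrices of size at most six give all the surfaces of small defect (\S~\ref{sec:lattices}). For the others we let Frobenius act on the Picard lattice by an involution. As in \cite{AEKS,BT}, its $(-1)$-eigenlattice must have no roots, and we arrange this with Siegel's formula (\S~\ref{sec:values}).

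\subsection*{A question}
Theorem~\ref{bigthm:maximum} concerns all K3 surfaces, but Theorems~\ref{bigthm:interval} and~\ref{bigthm:gaps} do not treat the values $N\equiv 1\bmod p$. They also leave the following open.

\begin{question*}
Which integers $N<q^2-20q+C\sqrt q$ are the number of points on an ordinary K3 surface over $\bF_q$?
\end{question*}

In view of \cite{AEKS}, an answer is likely to depend on the classification of definite lattices of rank $17$ and $19$ with small determinant and no roots.

\section{The eigenvalues of Frobenius}\label{sec:eigenvalues}

Throughout, $\ell\neq p$ is a prime, $U$ is the hyperbolic plane, the lattice $E_8$ is negative definite, and a \emph{root} of a lattice is a vector of square $-2$.

\subsection{Admissible polynomials}
Let $X$ be a K3 surface over $\bF_q$, and let $\gamma_1,\ldots,\gamma_{22}$ be the eigenvalues of $q^{-1}\Frob$ on $\rH^2(X_{\bar\bF_q},\bQ_\ell)$, where $\Frob$ is the geometric Frobenius. By the trace formula
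\[
	\delta(X)=q\sum_i(1-\gamma_i).
\]
We use the following known facts.
\begin{enumerate}
\item[(F1)] The $\gamma_i$ have absolute value $1$, and $q\prod_i(x-\gamma_i)\in\bZ[x]$. See \cite{Deligne72,KS16}.
\item[(F2)] Normalize the $p$-adic valuation by $v(q)=1$. If $X$ has finite height $h$, then the $v(\gamma_i)$ are $-1/h$, $0$, $1/h$, with multiplicities $h$, $22-2h$, $h$. If $h=\infty$ they all vanish. See \cite[Ch.~18]{Huybrechts16}.
\item[(F3)] The Tate conjecture holds for $X$, by work of Nygaard--Ogus, Maulik, Charles, Madapusi Pera and Kim--Madapusi Pera (see \cite{IIK21}). Hence so does the Artin--Tate formula \cite{Milne75}
\[
	q\prod_{\gamma_i\neq1}(1-\gamma_i)=|\Br X|\cdot|\disc\Pic X|,
\]
and $|\Br X|$ is a square \cite{LLR05}.
\end{enumerate}

\begin{definition*}
A polynomial $P=qy^n-\delta y^{n-1}+\cdots\in\bZ[y]$ of degree $n\geq1$ is \emph{admissible}, with \emph{defect} $\delta$, if all its roots lie in the real interval $(0,4)$ and $P(4)$ is a square.
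\end{definition*}

The square condition in the next proposition is that of \cite{EJ15}. We include the short proof, which covers $p=2$.

\begin{proposition}\label{prop:admissible}
Assume $\delta(X)<2q$. Then the number of $i$ with $\gamma_i\neq1$ is even, say $2n$. If $n=0$, then $q$ is a square. If $n>0$, then $\delta(X)$ is the defect of an admissible polynomial of degree $n$.
\end{proposition}

\begin{proof}
Every $1-\gamma_i$ has non-negative real part, so no $\gamma_i$ equals $-1$. The eigenvalues different from $1$ therefore form conjugate pairs $\gamma_j,\bar\gamma_j$, with $j=1,\ldots,n$. Put
\[
	y_j:=2-\gamma_j-\bar\gamma_j\in(0,4),\qquad P:=q\prod_{j=1}^n(y-y_j).
\]
By (F1) we have $P\in\bZ[y]$, and $q\sum y_j=\delta(X)$.

Frobenius acts on $\Pic X_{\bF_{q^2}}$ with order at most two and without eigenvalue $-1$, so $\Pic X_{\bF_{q^2}}=\Pic X$. Dividing the Artin--Tate formula over $\bF_{q^2}$ by the one over $\bF_q$ gives
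\[
	P(4)=q\prod_{\gamma_i\neq1}(1+\gamma_i)=\frac{|\Br X_{\bF_{q^2}}|}{|\Br X|}.
\]
This is a square by (F3).
\end{proof}

\begin{lemma}\label{lemma:polynomials}
Let $P=qy^n-\delta y^{n-1}+\cdots\in\bZ[y]$ have only positive real roots.
\begin{enumerate}
\item We have $\delta\geq nq^{1-1/n}$, and this bound increases with $n$.
\item If $p\nmid\delta$ and $P$ is reducible over $\bQ$, then $P$ has a non-constant monic factor in $\bZ[y]$, and $\delta>q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product of the roots is at least $1/q$, so (i) follows from the inequality of arithmetic and geometric means. For (ii), write $P=P_1P_2$ with non-constant $P_i\in\bZ[y]$. If $p$ divided both leading coefficients it would divide $\delta$. So we may take $P_1$ monic, and then the sum of its roots is at least $1$.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
Every K3 surface $X$ over $\bF_q$ satisfies $\delta(X)\geq 4q-\mu(q)$.
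\end{proposition}

\begin{proof}
Put $\delta_0:=4q-\mu(q)$. If $q$ is a square then $\delta_0=0$, so assume it is not.

\medskip\noindent\emph{The size of $\delta_0$}.
We claim that
\begin{equation}\label{eq:small}
	\delta_0\leq \min(2q,\,3q^{2/3}).
\end{equation}
For $q=2,3,5$ we have $\delta_0=4,6,4$, and (\ref{eq:small}) holds. Let $q\geq7$, so that $4\sqrt q<3q^{2/3}<2q$. If $q$ is not special, then $\delta_0\leq 2m<4\sqrt q$. If $q$ is special, then it is not a prime and not one of $8$, $27$, $32$, $125$, so $q\geq128$. In the two cases of Theorem~\ref{bigthm:maximum} we have respectively
\[
	\delta_0\leq 3m+1,\qquad
	\delta_0=(2\sqrt q-m+1)(2\sqrt q+m-1)<\tfrac{\sqrt5+1}{2}\cdot4\sqrt q.
\]
Both bounds are less than $6.5\sqrt q$, while $3q^{1/6}>6.7$. This proves (\ref{eq:small}).

\medskip\noindent\emph{Reduction to two cases}.
Suppose that $\delta:=\delta(X)<\delta_0$. By (\ref{eq:small}), Proposition~\ref{prop:admissible} and Lemma~\ref{lemma:polynomials}, the integer $\delta$ is the defect of an admissible polynomial of degree $n\in\{1,2\}$. Multiplying by $y$ if $n=1$, we get a polynomial $qy^2-\delta y+D$ with real roots, and an integer $t>0$, such that
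\[
	0\leq D\leq\frac{\delta^2}{4q},\qquad t^2=16q-4\delta+D.
\]
Here $D=0$ if and only if $n=1$. We find $\sqrt D\leq \delta/(2\sqrt q)$ and $t\leq4\sqrt q-\delta/(2\sqrt q)$. Hence
\begin{equation}\label{eq:tD}
	t+\sqrt D\leq4\sqrt q<2m+2,\qquad \frac{t^2-D}{4}=4q-\delta>\mu(q).
\end{equation}
Since $D\equiv t^2\bmod 4$, the first inequality gives $t\leq2m$. The second then gives $\mu(q)<m^2$, so $q$ is special. As $\mu(q)\geq(m-1)^2$, it also gives $t\geq2m-1$. Thus $(t,D)$ is one of
\[
	(2m,0),\qquad(2m-1,1),\qquad(2m-1,5),
\]
with $4q-\delta$ equal to $m^2$, $m^2-m$, $m^2-m-1$ respectively. In the third case (\ref{eq:tD}) says that $2\sqrt q-m\geq(\sqrt5-1)/2$ and $\mu(q)<m^2-m-1$, contrary to the definition of $\mu$.

\medskip\noindent\emph{The case $q>3$}.
In the two remaining cases $p$ divides $\delta$, so $X$ has height $h\geq2$ by (F2). If $D=0$, then only two of the $\gamma_i$ differ from $1$, so $h=\infty$ and $v(m^2)\geq1$. If $D=1$, then $v(\delta)\geq1/2$ gives $v(m^2-m)\geq1/2$. In both cases $v(m)\geq 1/2$, so the integer $\sqrt{pq}$ divides $m$. Since $m<2\sqrt q$, this forces $p\leq3$ and $m=\sqrt{pq}$. But then $(2-\sqrt3)\sqrt q<1$, which is false for $q\geq128$.

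\medskip\noindent\emph{The case $q=3$}.
Now $m=3$ and $m^2-m=\mu(3)$, so $D=0$ and $\delta=3$. The two eigenvalues different from $1$ are the roots of $x^2-x+1$. By the Tate conjecture $\Pic X_{\bar\bF_3}$ has rank $22$, and so its discriminant group is killed by $3$ \cite{Artin74b}.

Let $L$ be the orthogonal complement of $\Pic X$ in $\Pic X_{\bar\bF_3}$. It is even and negative definite of rank two, and Frobenius $\sigma$ acts on it with order six. Hence $L$ is a root lattice $A_2$ with its form multiplied by some integer $k\geq1$. Since $1-\sigma$ maps $\Pic X_{\bar\bF_3}$ into $L$ and is invertible on $L$, we have $\Pic X_{\bar\bF_3}=\Pic X\oplus L$. The discriminant group of $L$ has exponent $3k$, so $k=1$. Thus there is a root orthogonal to an ample class, which contradicts Riemann--Roch.
\end{proof}

\section{Good reduction}\label{sec:reduction}

Let $K$ be a finite extension of $\bQ_p$ with residue field $k$. We say that a K3 surface over $K$ has \emph{potentially good reduction} if, after a finite extension of $K$, it is the generic fiber of a smooth proper algebraic space over $\cO_K$. In this section we prove the following.

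\begin{theorem}\label{thm:reduction}
Let $Y$ be a K3 surface over $K$ such that $\Pic Y_{\bar K}$ contains $U\oplus E_8$. Assume that $\rH^2(Y_{\bar K},\bQ_\ell)$ is unramified and pure of weight $2$. Then $Y$ has potentially good reduction.
\end{theorem}

The hypotheses are preserved by finite extensions of $K$, which we will make without comment.

\subsection{Weierstrass equations}
Give the variables $t,x,y$ the weights $6,14,21$, and put $f_0:=y^2-x^3-t^7$. Let $\cA$ be the affine space over $\bZ_p$ of polynomials of the form $f_0+(\text{terms of weight}<42)$. Over $\bC$ this family was studied by Brieskorn \cite{Brieskorn81}. Its points are the Weierstrass equations
\[
	f=y^2+a_1xy+a_3y-x^3-a_2x^2-a_4x-a_6
\]
in which the $a_i$ are polynomials in $t$, with $\deg a_i\leq i$ for $i\leq4$ and $a_6$ monic of degree~$7$. The group $G$ of substitutions
\[
	t\mapsto t+c,\qquad x\mapsto x+r(t),\qquad y\mapsto y+s(t)x+u(t),
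\]
with $\deg r\leq2$, $\deg s\leq1$ and $\deg u\leq3$, acts on $\cA$. As a scheme, $G$ is an affine space of dimension $10$.

Rescaling $t,x,y$ according to their weights defines gradings on the coordinate rings of $\cA$ and $G$, compatible with the action. All coordinates have positive degree, and the origins are $f_0$ and $1$. By the graded Nakayama lemma, a graded morphism between such affine spaces over a field is finite as soon as the fiber over the origin is a single point.

\begin{lemma}\label{lemma:slice}
Let $f\in\cA(\bar K)$ be outside the $G$-orbit of $f_0$. After a substitution in $G(\bar K)$ and a rescaling, $f$ has integral coefficients and its reduction is outside the $G(\bar k)$-orbit of $f_0$.
\end{lemma}

\begin{proof}
We first check that the stabilizer of $f_0$ in $G(\bar k)$ is trivial. An element of it fixes the unique singular point of $f_0=0$, so $c=0$. Comparing coefficients then gives
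\[
	2s=2u=0,\qquad s^2=3r,\qquad 2su=3r^2,\qquad u^2=r^3.
\]
In every characteristic these imply $r=s=u=0$.

So the orbit map $g\mapsto gf_0$ is finite over $\bF_p$. Choose a homogeneous system of parameters for its image, and lift it to homogeneous functions $\varphi=(\varphi_1,\ldots,\varphi_{10})$ on $\cA$. Then $g=1$ is the only solution of $\varphi(gf_0)=0$ over $\bar k$. The same holds over $\bar K$, since any other solution could be rescaled to an integral one with non-trivial reduction. Hence $(g,f)\mapsto(\varphi(gf),f)$ is a finite morphism over $\bar K$ between affine spaces of the same dimension, and therefore surjective.

We may thus assume $\varphi(f)=0$. As $f\neq f_0$, we can rescale $f$ so that it is integral with reduction $\bar f\neq f_0$. If $\bar f=gf_0$, then $\varphi(gf_0)=0$ gives $g=1$, a contradiction.
\end{proof}

A point $f$ of $\cA$ defines a projective Weierstrass fibration over $\bP^1$, by viewing $a_i$ as a section of $\cO(2i)$.

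\begin{lemma}\label{lemma:singularities}
Let $f\in\cA(k)$ be outside the $G(\bar k)$-orbit of $f_0$, and let $W$ be the surface over $\bar k$ that it defines. Then $W$ has isolated singularities. If they are not all rational double points, then $\rH^2(W,\bQ_\ell)$ has a Frobenius eigenvalue of weight at most $1$.
\end{lemma}

\begin{proof}
At $t=\infty$ the section $a_i$ vanishes to order at least $i$ for $i\leq4$, and $a_6$ to order exactly $5$. So the only singular point of $W$ over $\infty$ is a rational double point of type $E_8$. In particular the singular locus has no horizontal component. Since the fibers are reduced, it is finite.

Let $w$ be a singular point that is not a rational double point. After a translation it lies over $t=0$. We claim that some substitution $x\mapsto x+r$, $y\mapsto y+sx+u$ with $r,s,u\in\bar k[[t]]$ makes $a_i$ divisible by $t^i$ for all $i$. If the discriminant is non-zero, this is the fact that minimal Weierstrass models have only rational double points \cite[\S~8]{Conrad15}. In general, add to the $a_i$ multiples of a high power of $t$ so that the discriminant becomes non-zero. This affects neither the claim nor, by finite determinacy \cite{BGM12}, the singularity at $w$.

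The divisibilities are preserved by substitutions with $t^2\mid r$, $t\mid s$ and $t^3\mid u$, so they can be achieved by an element of $G(\bar k)$. By the bounds on the degrees we then have
\[
	a_i=c_it^i\quad(i\leq4),\qquad a_6=c_6t^6+t^7,
\]
with $c_i\in\bar k$. Let $E$ be the Weierstrass cubic with coefficients $c_i$. If $E$ were cuspidal, a substitution with constants $(r,s,u)$ would bring it to the form $y^2=x^3$, and the substitution $(rt^2,st,ut^3)$ would take $f$ to $f_0$. So $E$ is smooth or nodal, and $\rH^1(E,\bQ_\ell)$ is non-zero of weight at most $1$.

Let $W'\to W$ be the blow-up of $w$ with weights $1,2,3$ on $t,x,y$. Its exceptional curve is $E$. In the chart $x=t^2x'$, $y=t^3y'$ the equation expresses $t$ as a polynomial in $x'$ and $y'$, so this chart is an affine plane. At the one remaining point of $E$, the curve $E$ is a smooth Cartier divisor on $W'$. Hence $W'$ is a normal proper rational surface, and $\rH^1(W',\bQ_\ell)=0$. The lemma follows from the exact sequence
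\[
	\rH^1(W',\bQ_\ell)\longrightarrow\rH^1(E,\bQ_\ell)\longrightarrow\rH^2(W,\bQ_\ell).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:reduction}}

\begin{proof}
The sublattice $U$ gives an elliptic fibration with a section on $Y_{\bar K}$, whose reducible fibers correspond to the components of the root system of $U^\perp$. Being unimodular, $E_8$ is one of these components. So there is a fiber of type $\mathrm{II}^*$, which we place at $t=\infty$. Then $Y_{\bar K}$ has a Weierstrass equation $y^2=x^3+a_4x+a_6$ with $\deg a_4\leq4$ and $a_6$ monic of degree $7$. This is a point $f$ of $\cA$. It is outside the orbit of $f_0$, because $f_0=0$ is a rational surface.

Normalize $f$ as in Lemma~\ref{lemma:slice}, and let $\cW$ be the Weierstrass fibration over $\bP^1_{\cO_K}$ that it defines. It is a flat projective local complete intersection over $\cO_K$. Its generic fiber has rational double points and minimal resolution $Y$, and Lemma~\ref{lemma:singularities} applies to its geometric special fiber $W$.

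For a flat local complete intersection of relative dimension $2$, the complex of vanishing cycles $\rR\Phi(\bQ_\ell)[2]$ is perverse (see \cite[\S~4]{Illusie94} and \cite[\S\S~1--2]{Illusie03}). Here it is supported on the finitely many singular points of $W$, so $\rR^i\Phi(\bQ_\ell)=0$ for $i\neq2$. Hence the first of the Galois equivariant maps
\[
	\rH^2(W,\bQ_\ell)\longrightarrow\rH^2(\cW_{\bar K},\bQ_\ell)\longrightarrow\rH^2(Y_{\bar K},\bQ_\ell)
\]
is injective. So is the second, since the exceptional curves form trees of rational curves. Therefore $\rH^2(W,\bQ_\ell)$ is pure of weight $2$, and $W$ has only rational double points. Artin's simultaneous resolution \cite{Artin74a} of $\cW$ gives the required model.
\end{proof}

\section{From lattices to K3 surfaces}\label{sec:lattices}

\subsection{An existence criterion}
Let $M$ be a lattice and $\gamma$ an isometry of $M\otimes\bQ$. Write $\NS(M,\gamma)$ for the sublattice of vectors in $M$ fixed by some power of $\gamma$. We consider the following conditions.
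\begin{enumerate}
\item[(L1)] $M$ is even and unimodular of signature $(3,19)$, and $\gamma$ is semi-simple with all eigenvalues of absolute value $1$.
\item[(L2)] The index $[M+\gamma M:M]$ divides $q$, and the integer $q\tr\gamma$ is prime to $p$.
\item[(L3)] $\NS(M,\gamma)$ has signature $(1,\rho-1)$ for some $\rho\geq16$. It contains a $\gamma$-invariant vector of positive square that is orthogonal to none of its roots.
\end{enumerate}

\begin{lemma}\label{lemma:slopes}
If \textup{(L1)} and \textup{(L2)} hold, then $F:=q\gamma$ preserves $M$, and $M\otimes\bZ_p$ is a direct sum of submodules $M^0,M^1,M^2$ of ranks $1,20,1$ with $FM^s=q^sM^s$.
\end{lemma}

\begin{proof}
The first assertion is clear. Write $M\otimes\bZ_p=M^0\oplus M'$ with $F$ invertible on $M^0$ and topologically nilpotent on $M'$. Since $\tr F$ is a unit, $M^0\neq0$. We have
\[
	(M+\gamma M)/M\;\cong\; q^{-1}M^0/M^0\;\oplus\;(M'+\gamma M')/M'.
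\]
So (L2) forces $M^0$ to have rank $1$, and $\gamma M'\subset M'$. Now write $M'=M^1\oplus M^2$ with $\gamma$ invertible on $M^1$ and topologically nilpotent on $M^2$. The eigenvalues of an isometry are stable under inversion, so $M^2$ has rank $1$ and $\gamma M^2=qM^2$.
\end{proof}

Let $K$ be the fraction field of $W(\bF_q)$. The next statement is what the proof of essential surjectivity in \cite{Taelman20} gives for a single lattice.

\begin{theorem}[Taelman {\cite[\S\S~4.3--4.4]{Taelman20}}]\label{thm:taelman}
Let $(M,\gamma)$ satisfy \textup{(L1)--(L3)}. Let $\iota\colon K\to\bC$ be an embedding for which $(M^0\oplus M^2)\otimes_{\bZ_p,\iota}\bC$ is the complexification of a positive definite plane in $M\otimes\bR$. Then there is a K3 surface $Y$ over $K$ such that
\begin{enumerate}
\item $\Pic Y_{\bar K}\cong\NS(M,\gamma)$,
\item $\rH^2(Y_{\bar K},\bQ_\ell)$ is unramified, and isomorphic to $M\otimes\bQ_\ell$ with $\Frob$ acting as~$q\gamma$,
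\item if $Y$ has potentially good reduction, then it has a smooth projective model over $W(\bF_q)$.\qed
\end{enumerate}
\end{theorem}

Indeed, by Lemma~\ref{lemma:slopes} the pair $(M,q\gamma)$ satisfies conditions (M1)--(M4) of \cite{Taelman20}, and the chamber containing the vector in (L3) satisfies (M5). The hypothesis on $\iota$ is not spelled out there. We include it because it is needed for the Hodge structure defined by the $M^s$ to be that of a complex K3 surface.

\begin{theorem}\label{thm:existence}
If $(M,\gamma)$ satisfies \textup{(L1)--(L3)}, then there is a K3 surface $X$ over $\bF_q$ with $|X(\bF_q)|=q^2+1+q\tr\gamma$.
\end{theorem}

\begin{proof}
Let $T$ be the orthogonal complement of $\NS(M,\gamma)$. It has signature $(2,20-\rho)$. The eigenvalues of $\gamma$ on $T$ are integral away from $p$, have absolute value $1$, and are not roots of unity. By Kronecker's theorem, every irreducible factor of their characteristic polynomial has a non-integral root in $\bar\bQ_p$. By Lemma~\ref{lemma:slopes} there is only one such root, namely the eigenvalue $\lambda_p\in\bQ_p$ on $M^0$. So the polynomial is irreducible.

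It follows that $T\otimes\bR$ is an orthogonal sum of definite $\gamma$-stable planes. Exactly one of them is positive; let $\lambda\in\bC$ be an eigenvalue of $\gamma$ on it. As $\lambda$ and $\lambda_p$ have the same minimal polynomial, there is an embedding $\iota\colon K\to\bC$ with $\iota(\lambda_p)=\lambda$. It satisfies the hypothesis of Theorem~\ref{thm:taelman}, and we obtain a surface $Y$.

Since $T$ has rank at most $6$, it embeds primitively in $U^2\oplus E_8$ \cite[Thm.~1.12.4]{Nikulin79}. The orthogonal complement of this copy of $T$ in $U^3\oplus E_8^2$ contains $U\oplus E_8$. It has the same signature and discriminant form as $\NS(M,\gamma)$, and hence is isomorphic to it \cite[Cor.~1.13.3]{Nikulin79}. By Theorem~\ref{thm:reduction} the surface $Y$ has potentially good reduction. We take for $X$ the special fiber of the model in Theorem~\ref{thm:taelman}(iii).
\end{proof}

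\subsection{Seifert matrices}

\begin{lemma}\label{lemma:seifert}
Let $S$ be an integral $r\times r$ matrix with $\det S=\pm q$, and assume that $B:=S+S^t$ is non-degenerate. Let $T$ be the even lattice $(\bZ^r,B)$. Then $\gamma:=-S^{-1}S^t$ is an isometry of $T\otimes\bQ$, with characteristic polynomial $\det(xS+S^t)/\det S$. If $T$ is a sublattice of an integral lattice $M$, and $\gamma$ is extended by the identity on $T^\perp$, then $[M+\gamma M:M]$ divides $q$.
\end{lemma}

\begin{proof}
We have $\gamma^tS\gamma=S$ and $x-\gamma=S^{-1}(xS+S^t)$, which gives the first assertion. In particular $1-\gamma=S^{-1}B$. The orthogonal projection of $M$ to $T\otimes\bQ$ lies in $B^{-1}\bZ^r$, so $(1-\gamma)M\subset S^{-1}\bZ^r$. Hence $(M+\gamma M)/M$ is a subquotient of the group $S^{-1}\bZ^r/\bZ^r$ of order $q$.
\end{proof}

Given integers $t,b_0,\ldots,b_{n-1}$, define a bilinear form $S_{2n}$ on the free module with basis $u_0,v_0,\ldots,u_{n-1},v_{n-1}$ by
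\begin{gather*}
	S_{2n}(u_0,u_0)=1,\qquad S_{2n}(u_0,v_0)=t,\qquad S_{2n}(v_i,v_i)=b_i\quad(i\geq0),\\
	S_{2n}(v_{i-1},u_i)=S_{2n}(u_i,v_{i-1})=S_{2n}(u_i,v_i)=1\quad(i\geq1),
\end{gather*}
all other entries being zero. Let $S_{2n-1}$ be the form obtained by omitting $u_0$. Note that $u_1,\ldots,u_{n-1}$ span a totally isotropic subspace.

\begin{lemma}\label{lemma:determinant}
With $w:=x+2+x^{-1}$ we have
\begin{align*}
	\det(xS_{2n-1}+S_{2n-1}^t)&=(x+1)(-x)^{n-1}\sum_i b_iw^i,\\
	\det(xS_{2n}+S_{2n}^t)&=(-x)^n\Big(t^2-\sum_i b_iw^{i+1}\Big).
\end{align*}
\end{lemma}

\begin{proof}
The matrices are tridiagonal, so their determinants are sums over the partial matchings of neighbouring basis vectors. The pairs $\{u_0,v_0\}$, $\{v_{i-1},u_i\}$ and $\{u_i,v_i\}$, with $i\geq1$, contribute factors $-xt^2$, $-xw$ and $-x$. An unmatched vector contributes its diagonal entry, which vanishes for $u_1,\ldots,u_{n-1}$.

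For $S_{2n-1}$ a non-zero term therefore leaves exactly one $v_i$ unmatched. The $u_j$ with $j\leq i$ are matched to the left and the others to the right, which gives $(x+1)b_i(-xw)^i(-x)^{n-1-i}$. For $S_{2n}$ the terms with $u_0$ unmatched add up to $x+1$ times the previous determinant, and the only other term is $t^2(-x)^n$. Since $(x+1)^2=xw$, the formulas follow.
\end{proof}

\begin{theorem}\label{thm:realization}
Let $P$ be an irreducible admissible polynomial of degree $n\leq3$ whose defect $\delta$ is prime to $p$. Then $\delta$ is the defect of a K3 surface over $\bF_q$.
\end{theorem}

\begin{proof}
Let $y_1,\ldots,y_n$ be the roots of $P$. Since $P(4)$ is a square, we can write $P(4-w)=t^2-\sum b_iw^{i+1}$ with integers $t$ and $b_i$. For $S=S_{2n}$, Lemma~\ref{lemma:determinant} gives
\[
	\det(xS+S^t)=(-x)^nP(2-x-x^{-1})=q\prod_{j=1}^n\big(x^2-(2-y_j)x+1\big).
\]
So $\det S=q$ and $\det(S+S^t)\neq0$. Let $T$ and $\gamma$ be as in Lemma~\ref{lemma:seifert}. The eigenvalues of $\gamma$ are distinct, non-real and of absolute value $1$. None is a root of unity, because the $y_j$ are conjugate and their sum $\delta/q$ is not an integer.

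Thus $T\otimes\bR$ is an orthogonal sum of $n$ definite planes. If $n\geq2$ they do not all have the same sign, since $u_1$ is isotropic. As $n\leq3$, we can therefore arrange that $T$ has signature $(2,2n-2)$, replacing $S$ by $-S$ if necessary. This does not change~$\gamma$.

Embed $T$ primitively in $M:=U^3\oplus E_8^2$ \cite[Thm.~1.12.4]{Nikulin79}, and extend $\gamma$ by the identity on $T^\perp$. Then (L1) holds and $q\tr\gamma=22q-\delta$, so (L2) follows from Lemma~\ref{lemma:seifert}. The lattice $\NS(M,\gamma)=T^\perp$ has signature $(1,21-2n)$ and is fixed by $\gamma$, so (L3) holds as well. Now apply Theorem~\ref{thm:existence}.
\end{proof}

\section{Surfaces with a given number of points}\label{sec:values}

\subsection{The maximum}

\begin{proof}[Proof of Theorem \ref{bigthm:maximum}]
By Proposition~\ref{prop:upper} it suffices to find a K3 surface of defect at most $\delta_0=4q-\mu(q)$.

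For every $p$, Sch\"utt \cite{Schuett12} has constructed a K3 surface over $\bF_p$ whose Picard group over $\bF_p$ has rank $21$. Its remaining eigenvalue $\gamma_i$ is $\pm1$. So it has defect $0$ over $\bF_q$ when $q$ is a square, and defect at most $4$ when $q=2$. This settles these cases. For $q=3$ it has defect at most $6$, which settles that case too.

Let $q>3$ be a non-square. If $\mu(q)$ is $m^2$ or $(m-1)^2$, then it is a square prime to $p$, and Theorem~\ref{thm:realization} applies to $P=qy-\delta_0$.

Finally, let $\mu(q)=m^2-m-1$. Take $P=qy^2-\delta_0y+5$, so that $P(4)=(2m-1)^2$ and $\delta_0\equiv1\bmod p$. Put $s_\pm:=m+(-1\pm\sqrt5)/2$. Then $0<s_\pm\leq2\sqrt q$ and $\delta_0=4q-s_+s_-$, so the discriminant of $P$ is
\[
	\delta_0^2-4q(s_+-s_-)^2=(4q-s_+^2)(4q-s_-^2)\geq0.
\]
The roots of $P$ are thus real and positive, and their sum is $\delta_0/q\leq(3m+1)/q<1$. So $P$ is admissible, and it is irreducible by Lemma~\ref{lemma:polynomials}. Theorem~\ref{thm:realization} applies again.
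\end{proof}

\subsection{Small defects}

\begin{proof}[Proof of Theorem \ref{bigthm:gaps}\textup{(i)}]
If $\delta$ is the defect of a K3 surface, then by Proposition~\ref{prop:admissible} and Lemma~\ref{lemma:polynomials} it is the defect of an admissible $P$ of degree $n\leq3$. The cubic $y^{3-n}P$ has the required properties. Conversely, dividing such a cubic by the largest possible power of $y$ gives an admissible polynomial. It is irreducible since $\delta<q$, and Theorem~\ref{thm:realization} applies.
\end{proof}

For large $q$ this criterion amounts to the existence of a square in a short interval.

\begin{lemma}\label{lemma:window}
Fix $0<\xi<1/2$, and let $q$ be sufficiently large in terms of $\xi$. Let $\delta$ be prime to $p$, with $\xi q^{3/4}\leq\delta\leq10q^{3/4}$. Let $\Sigma$ be the set of integers $e$ for which $64q-16\delta+e$ is a square.
\begin{enumerate}
\item If $\delta<4q^{3/4}$ and $\delta$ is not a gap, then some $e\in\Sigma$ satisfies $0\leq eq/\delta^2\leq4/3$.
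\item If some $e\in\Sigma$ satisfies $\xi\leq eq/\delta^2\leq4/3-\xi$, then $\delta$ is not a gap.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take the cubic in Theorem~\ref{bigthm:gaps}(i). Its roots lie in $[0,1)$, so $0\leq e_3\leq e_2\leq\delta^2/(3q)$, and $e=4e_2-e_3$ will do.

For (ii), let $\Omega\subset\bR^2$ be the bounded open set of $(\alpha,\beta)$ such that $z^3-z^2+\alpha z-\beta$ has three distinct positive roots. It projects onto the interval $0<\alpha<1/3$. By compactness there is an $r>0$, depending only on $\xi$, such that every $\alpha\in[\xi/4,\,1/3-\xi/4]$ is the first coordinate of the center of a disc of radius $r$ in $\Omega$. Let $(\alpha,\beta)$ be such a center with $\alpha=eq/(4\delta^2)$.

Choose an integer $e_3\equiv-e\bmod4$ with $|e_3-\beta\delta^3/q^2|\leq2$, and put $e_2:=(e+e_3)/4$. Since $\delta^3/q^2\asymp q^{1/4}$ and $\delta^2/q\asymp q^{1/2}$, we have
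\[
	\Big(\frac{e_2q}{\delta^2},\,\frac{e_3q^2}{\delta^3}\Big)=(\alpha,\beta)+O_\xi(q^{-1/4}).
\]
For large $q$ this point lies in $\Omega$. Substituting $y=\delta z/q$, we see that $P=qy^3-\delta y^2+e_2y-e_3$ has three positive roots. Their sum is $\delta/q<1$, and $P(4)=64q-16\delta+e$ is a square. So $P$ is admissible and irreducible, and Theorem~\ref{thm:realization} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bigthm:gaps}\textup{(ii)}]
Let $\delta\leq3q$ be prime to $p$, and write $\delta=\kappa q^{3/4}$.

\medskip\noindent\emph{The range $\kappa\geq10$}.
The positive real numbers $t$ with
\[
	16q-4\delta<t^2<16q-4\delta+\frac{\delta^2}{4q}
\]
are less than $4\sqrt q$, so they form an interval of length at least $\kappa^2/32>3$. For each integer $t$ in it, the polynomial $qy^2-\delta y+(t^2-16q+4\delta)$ is admissible. By Lemma~\ref{lemma:polynomials} it is irreducible unless it vanishes at $1$ or $2$, which happens for at most two values of $t$. By Theorem~\ref{thm:realization}, $\delta$ is not a gap.

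\medskip\noindent\emph{The range $2\sqrt3+\eta\leq\kappa\leq10$, for fixed $\eta>0$}.
Consecutive squares below $64q$ differ by at most $16\sqrt q$. The interval for $e$ in Lemma~\ref{lemma:window}(ii) has length $(4/3-2\xi)\kappa^2\sqrt q$, which is larger if $\xi$ is small in terms of $\eta$. So for large $q$ there are no gaps in this range.

\medskip\noindent\emph{The range $\kappa<2\sqrt3$}.
For any integer $\delta$ in this range, let $e(\delta)$ be the least non-negative element of $\Sigma$. When $\delta$ increases by $1$, the number $e(\delta)$ increases by $16$, unless $64q-16\delta$ reaches or passes a square, in which case it drops below $16$. The range thus splits into runs of $(1+o(1))\sqrt q$ consecutive integers, along each of which $e(\delta)$ grows linearly from $O(1)$ to $(16+o(1))\sqrt q$.

Consider a run with $\kappa\geq\xi$. By Lemma~\ref{lemma:window}(i) it contains at least
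\[
	\Big(1-\frac1p\Big)\Big(1-\frac{\kappa^2}{12}+o(1)\Big)\sqrt q
\]
gaps, and by Lemma~\ref{lemma:window}(ii) at most $O(\xi\sqrt q)$ more. In particular there are gaps with $\kappa$ arbitrarily close to $2\sqrt3$. Summing over the runs and letting $\xi$ and $\eta$ tend to $0$ gives the number of gaps, since
\[
	\int_0^{2\sqrt3}\Big(1-\frac{\kappa^2}{12}\Big)\,d\kappa=\frac4{\sqrt3}.\qedhere
\]
\end{proof}

\subsection{Large defects}

\begin{lemma}\label{lemma:rootless}
There is a constant $d_0$ with the following property. If $L$ is an even negative definite lattice of rank $1$ or of rank between $4$ and $17$, and $|\disc L|\geq d_0$, then the genus of $L$ contains a lattice without roots.
\end{lemma}

\begin{proof}
Rank $1$ is clear, so let $L$ have rank $r\geq4$. Put $d:=|\disc L|$ and $Q(x):=-x^2/2$. By Siegel's formula \cite[\S~6.8]{Kitaoka93}, a weighted average of the number of roots over the genus equals $c_rd^{-1/2}\prod_l\alpha_l$. Here $c_r$ depends only on $r$, the product is over all primes $l$, and
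\[
	\alpha_l=\lim_{j\to\infty}\,l^{-j(r-1)}\,\big|\{x\in L/l^jL \mid Q(x)\equiv1\bmod l^j\}\big|.
\]
If $l\nmid2d$, then counting points on a smooth quadric gives $\alpha_l\leq1+l^{-2}$. For any $l$, the form $Q$ represents all squares of units modulo $l^j$ equally often. There are at least $l^j/8$ of these, so $\alpha_l\leq8$. The average is therefore $O(8^{\omega(d)}d^{-1/2})$, where $\omega(d)$ is the number of prime factors of $d$. This is less than $1$ for large $d$.
\end{proof}

\begin{proposition}\label{prop:large}
Let $P=qy^2-ey+D\in\bZ[y]$ be irreducible with both roots in $(0,4)$. Assume that $p\nmid e$ and $D\geq d_0$. Then for $k=0$ and for $3\leq k\leq16$ there is a K3 surface $X$ over $\bF_q$ with
\[
	|X(\bF_q)|=q^2+1+(12-2k)q+e.
\]
\end{proposition}

Note that $P(4)$ is not required to be a square.

\begin{proof}
Let $y_1,y_2$ be the roots of $P$, and write $P(4-w)=b_0+b_1w+b_2w^2$. For $S=S_5$, Lemma~\ref{lemma:determinant} gives
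\[
	\det(xS+S^t)=q(x+1)\prod_{j=1}^2\big(x^2-(2-y_j)x+1\big).
\]
So $\det S=q$, and the lattice $T$ of Lemma~\ref{lemma:seifert} has determinant $2D$. Denote its isometry by $\gamma_0$. The vectors $u_1,v_1,u_2,v_2$ span a copy of $U^2$, so $T\cong U^2\oplus\langle2D\rangle$ has signature $(3,2)$. On the other hand, $T\otimes\bR$ is the orthogonal sum of two definite $\gamma_0$-stable planes and the $(-1)$-eigenline of $\gamma_0$. Hence this line is positive, and the planes have opposite signs. As in the proof of Theorem~\ref{thm:realization}, the eigenvalues on the planes are not roots of unity.

Embed $T$ in $U^3$ with orthogonal complement $\langle-2D\rangle$, and extend $\gamma_0$ by the identity. Let $\tau$ be the product of the reflections in $k$ orthogonal roots of $E_8^2$, and put
\[
	M_1:=U^3\oplus E_8^2,\qquad\gamma_1:=(-\gamma_0)\oplus\tau.
\]
Then $q\tr\gamma_1=(e-4q)+(16-2k)q$, and by Lemma~\ref{lemma:seifert} the pair $(M_1,\gamma_1)$ satisfies (L1) and (L2). The lattice $\NS(M_1,\gamma_1)$ is the orthogonal complement of the two planes. It has signature $(1,17)$, and $\gamma_1$ acts on it as an involution fixing a positive vector. The $(-1)$-eigenlattice $L$ is negative definite of rank $k+1$. It has $\langle-2D\rangle$ as an orthogonal summand, so $|\disc L|\geq d_0$.

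By Lemma~\ref{lemma:rootless} there is a negative definite lattice $L'$ without roots and an isometry $L\otimes\hat\bZ\cong L'\otimes\hat\bZ$. Let $M\subset(L'\oplus L^\perp)\otimes\bQ$ be the lattice whose completion corresponds to $M_1\otimes\hat\bZ$ under this isometry. Let $\gamma$ act as $-1$ on $L'$ and as $\gamma_1$ on $L^\perp\otimes\bQ$. The pairs $(M,\gamma)$ and $(M_1,\gamma_1)$ are isomorphic over $\hat\bZ$ and over $\bR$. So $(M,\gamma)$ satisfies (L1), (L2) and the first part of (L3), and its $(-1)$-eigenlattice is $L'$.

Consequently no root of $\NS(M,\gamma)$ is orthogonal to all $\gamma$-invariant vectors. The hyperplanes orthogonal to roots are locally finite in the positive cone, so some positive invariant vector lies on none of them. Thus (L3) holds, and Theorem~\ref{thm:existence} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bigthm:interval}]
Put $C_0:=2\sqrt{d_0+4}$, and assume that $q>16$ and $C_0\sqrt q\leq q$. Let $e$ be prime to $p$, with $C_0\sqrt q\leq e\leq7q$. Let $D$ be one of the four largest integers less than $e^2/(4q)$, and put $P=qy^2-ey+D$. Then $D\geq d_0$ and
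\[
	P(4)\geq\frac{(8q-e)^2}{4q}-4>0,
\]
so both roots of $P$ lie in $(0,4)$. By Lemma~\ref{lemma:polynomials}, $P$ is irreducible unless it vanishes at $1$, $2$ or $3$. Hence Proposition~\ref{prop:large} applies for at least one of the four choices of $D$.

The intervals $[(12-2k)q+C_0\sqrt q,\,(19-2k)q]$, for $k=0$ and $3\leq k\leq16$, cover $[-20q+C_0\sqrt q,\,19q]$. So every $N\not\equiv1\bmod p$ with
\[
	q^2-20q+1+C_0\sqrt q\;\leq\; N\;\leq\; q^2+19q+1
\]
is the number of points on a K3 surface over $\bF_q$. The larger values of $N$ in the theorem correspond to defects between $(2\sqrt3+\eta)q^{3/4}$ and $3q$, and for large $q$ these occur by Theorem~\ref{bigthm:gaps}(ii). The theorem follows, with $C=C_0+1$.
\end{proof}

\end{document}
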